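\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bc}{\mathbf C}
\newcommand{\br}{\mathbf R}
\newcommand{\bq}{\mathbf Q}
\newcommand{\bz}{\mathbf Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\bp}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
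\numberwithin{equation}{subsection}

\title{Monodromy Forced by Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Grothendieck's specialization theorem, the prime-to-$p$ fundamental group of a smooth complex projective variety is also that of a smooth projective variety in characteristic $p$, for all $p$ outside a finite set. We show that exceptional primes exist, and that every finite set of primes is the exceptional set of some surface. At such a prime the fundamental group alone forces bad reduction and infinite monodromy. We go on to construct a projective semistable log variety over $\bc$ whose nearby fiber has non-K\"ahler fundamental group and is not dominated by any K\"ahler manifold. In characteristic $p$, the same gluing shows that the logarithmic monodromy-weight conjecture implies the semisimplicity of Frobenius for supersingular hypersurfaces when $p$ is odd.
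\end{abstract}

\tableofcontents

\section{Introduction}

When a smooth projective variety degenerates, log geometry keeps enough information on the special fiber to rebuild the topology of the general one. Over $\bc$ this is done by the Betti realization of Kato and Nakayama~\cite{KN}. Achinger and Ogus~\cite{AO} show that the log special fiber determines the topology of the whole family near it, and they give formulas for the monodromy which have \'etale analogs in every characteristic. This paper studies two questions in the opposite direction. Can the topology of a variety oblige it to degenerate? And can a log fiber carry topology that no smooth variety has?

The first question has a simple formulation in terms of fundamental groups. Following Arapura~\cite{Ara}, let $\cP(p)$ be the class of prime-to-$p$ fundamental groups of smooth projective varieties over algebraically closed fields of characteristic $p$. For a smooth complex projective variety $X$, put
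\[
 \Ex(X):=\{\,p \ :\ \pi_1(X)^{(p')}\notin\cP(p)\,\}.
\]
By spreading out $X$ and applying the specialization theorem~\cite[X]{SGA1}, one sees that $\Ex(X)$ is finite. It is empty for curves and for abelian varieties, and one might expect it to be empty always. Indeed, bad reduction of $X$ and of all its deformations proves nothing here. A variety in characteristic $p$ with the right group may have any dimension, and it need not lift to characteristic zero. The known differences between the two characteristics go the other way. Serre~\cite{Ser61} found varieties which do not lift, and van Dobben de Bruyn~\cite{vDdB} found varieties not dominated by any that lift. Esnault, Srinivas, and Stix~\cite{ESS} detected non-liftability in the fundamental group, and Hu and Zhang~\cite{HZ} in the cohomology ring. We know of no earlier example in which $\Ex(X)$ is nonempty.

Our main result, Theorem~\ref{main.t}, determines all the possibilities:
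\begin{quote}
\emph{Every finite set of primes is equal to $\Ex(X)$ for some smooth complex projective surface $X$.}
\end{quote}
For the primes in this set, the group does not occur even among normal projective varieties. Moreover, any smooth projective variety over a $p$-adic field with this geometric fundamental group has a finite \'etale cover on whose $H^1$ the inertia group acts with infinite image (Corollary~\ref{mon.c}).

The obstruction is a counting argument. In characteristic zero there are infinitely many $\lambda$ for which the Legendre curve has complex multiplication by a given imaginary quadratic field $K$. If $p$ is odd and inert in $K$, there are at most $(p-1)/2$ such $\lambda$ in characteristic $p$, because they are all supersingular. We build a group from any realization of which one can extract $m$ \emph{distinct} parameters of this kind. Several ingredients are borrowed. We use Serre's quotient construction~\cite{Ser58} to record a finite group action in a fundamental group, as in~\cite{ESS}. We record an endomorphism by four subspaces of $H^1$, as Voisin does in~\cite{Voi}. Our fiber products are modeled on those of Dimca, Papadima, and Suciu~\cite{DPS}. The recovery of pencils from cup products goes back to Castelnuovo, de Franchis, and Catanese~\cite{Cat91}; since Hodge theory is not available to us, we use the group action and the Albanese variety instead. To show that no further primes are excluded, we choose the parameters along a chain of $2$-isogenies.

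We then turn to the second question. Here we use log varieties fibered over the union of a diagonal and a graph in the square of a curve. Over $\bc$, the graph of an automorphism of a Shimura curve gives a projective semistable log variety whose nearby fiber has non-K\"ahler fundamental group and is not dominated by any compact K\"ahler manifold (Theorem~\ref{kahler.t}). Normal crossing varieties with a semistable log structure but no smoothing have been known since~\cite{PP}. Our obstruction depends only on the homotopy type and survives domination.

In characteristic $p$ we use the graph of Frobenius. The central open problem about the monodromy of log fibers is the monodromy-weight conjecture, and we do not prove it. What we show is that its logarithmic form contains an open case of the semisimplicity of Frobenius (Theorem~\ref{frob.t}). For implications in the other direction, from conjectures on algebraic cycles to the monodromy-weight conjecture, see~\cite{Sai} and~\cite{KNU2}.

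\section{Cohomological preliminaries}

In this section we explain how maps to curves can be transported between two varieties with the same fundamental group, even when their characteristics differ.

\subsection{Notation and conventions}

Varieties are integral and, unless we say otherwise, defined over an algebraically closed field in which a fixed prime $\ell$ is invertible. We write $H^i(Z)$ for $H^i(Z,\bq_\ell)$ and ignore Tate twists. The pro-$\ell$ and prime-to-$p$ completions of a group $\pi$ are $\pi^{(\ell)}$ and $\pi^{(p')}$. A \emph{pencil} on a normal projective variety $Z$ is a morphism $f\colon Z\to D$ to a smooth projective curve with $f_*\cO_Z=\cO_D$.

\medskip
{\bf Algebraic subspaces.} If $Z$ is normal and projective, then $\Pic^0(Z)_{\rm red}$ is an abelian variety with rational Tate module $H^1(Z)$. We call a subspace of $H^1(Z)$ \emph{algebraic} if it is the rational Tate module of an abelian subvariety. Equivalently, it is $u^*H^1(A)$ for a morphism $u\colon Z\to A$ to an abelian variety, and we may take $u^*$ injective. Abelian varieties up to isogeny form an abelian category, on which the rational Tate module is exact and faithful. We therefore have the following facts.
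\begin{enumerate}
\item Sums and intersections of algebraic subspaces are algebraic. If a finite group $G$ acts on $Z$, so are their images under elements of $\bq[G]$.
\item Let $V$ and $V'$ be algebraic, with $V\cap V'=0$. A linear map $V\to V'$ whose graph in $V\oplus V'$ is algebraic comes from a homomorphism, up to isogeny, of the corresponding abelian varieties.
\end{enumerate}

{\bf Cup products.} We say that an isomorphism $\theta\colon H^1(Z_1)\to H^1(Z_2)$ \emph{respects cup products} if $\theta\otimes\theta$ identifies the kernels of the maps $H^1(Z_i)^{\otimes2}\to H^2(Z_i)$.

\begin{lemma}\label{group.l}
Let $X_1$ and $X_2$ be normal projective varieties, possibly over different fields, with an isomorphism $\pi_1(X_1)^{(\ell)}\cong\pi_1(X_2)^{(\ell)}$. Let $G$ be a finite quotient of this group and let $Z_i\to X_i$ be the corresponding Galois covers. Then there is a $G$-equivariant isomorphism $H^1(Z_1)\to H^1(Z_2)$ which respects cup products.
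\end{lemma}

\begin{proof}
Since $G$ is an $\ell$-group, the kernel $\Pi$ of the map to $G$ is the pro-$\ell$ fundamental group of each $Z_i$. The universal pro-$\ell$ cover of $Z_i$ has no $H^1$ with coefficients in $\bz/\ell^n$. By the Hochschild--Serre spectral sequence, $H^j(\Pi,\bz/\ell^n)\to H^j(Z_i,\bz/\ell^n)$ is bijective for $j=1$ and injective for $j=2$. These maps are equivariant and multiplicative. Now pass to the limit and tensor with $\bq$.
\end{proof}

\subsection{Pencils and cup products}

For a subspace $P\subseteq H^1(Z)$, let $P^2\subseteq H^2(Z)$ be the span of the products of two elements of $P$. If $P=u^*H^1(A)$ is algebraic and nonzero, then $P^2\ne0$, since it contains the pullback of an ample class on $A$.

\begin{lemma}\label{pencil.l}
Let $f\colon Z\to D$ be a pencil and let $P\subseteq f^*H^1(D)$ be a subspace with $P^2\neq0$. Then
\[
 f^*H^1(D)=\{\,v\in H^1(Z) : v\cup P\subseteq P^2\,\}.
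\]
\end{lemma}

\begin{proof}
We may assume that $n:=\dim Z\ge2$. The space $P^2$ is the line spanned by the class $\omega$ of a fiber $F$, so the left side is contained in the right. Let $v$ belong to the right side, and write $\omega=ab$ with $a,b\in P$. Then $v\omega=(va)b$ is a multiple of $\omega b$, which is zero.

Let $L$ be very ample, and cut $F$ by $n-2$ general members of $|L|$. We get a cycle $\sum m_k\Gamma_k$ with $m_k>0$; let $\tilde\Gamma_k$ be the normalization of the curve $\Gamma_k$. For every $w\in H^1(Z)$,
\[
 \sum_k m_k\int_{\tilde\Gamma_k}vw=\int_Z vw\,\omega L^{n-2}=0 .
\]
The pairing on $\bigoplus H^1(\tilde\Gamma_k)$ which appears on the left comes from a polarization of $\prod\Pic^0(\tilde\Gamma_k)$. It is nondegenerate on the image of $H^1(Z)$, since this image is the rational Tate module of an abelian subvariety. Hence $v$ lies in the kernel of $H^1(Z)\to\bigoplus H^1(\tilde\Gamma_k)$.

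This kernel is algebraic; write it as $u^*H^1(A)$ with $u^*$ injective. Then $u$ contracts every $\Gamma_k$, so $u^*M\cdot F\cdot L^{n-2}=0$ for a very ample $M$ on $A$. This number is the same for all fibers $F$, and it would be positive if $u$ were nonconstant on a component of $F$. Thus $u$ is constant on the fibers of $f$. It therefore factors through $f$, and $v\in f^*H^1(D)$.
\end{proof}

\begin{proposition}\label{transfer.p}
Let a finite group $G$ act on normal projective varieties $Z_1$ and $Z_2$, and let $\theta\colon H^1(Z_1)\to H^1(Z_2)$ be an equivariant isomorphism which respects cup products. Let $f_1\colon Z_1\to D_1$ be a pencil, and suppose that for some $e\in\bq[G]$,
\[
 0\neq eH^1(Z_1)\subseteq f_1^*H^1(D_1).
\]
Then there is a pencil $f_2\colon Z_2\to D_2$ with $f_2^*H^1(D_2)=\theta f_1^*H^1(D_1)$. If $G$ preserves this subspace, then it acts on $D_2$, and $f_2$ is equivariant.
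\end{proposition}

\begin{proof}
The subspaces $P_i:=eH^1(Z_i)$ are algebraic and correspond under $\theta$. Since $P_1^2$ is a line, so is $P_2^2$. It is spanned by a product of two classes of degree one, so its elements have square zero. Write $P_2=u^*H^1(A)$. The pullback of an ample class on $A$ is nonzero and has square zero, so $u(Z_2)$ is a curve. Let $f_2$ be the Stein factorization of $u$. Then $P_2\subseteq f_2^*H^1(D_2)$, and the first assertion follows from Lemma~\ref{pencil.l}, applied on both sides.

If $G$ preserves $f_2^*H^1(D_2)$, it preserves the line spanned by the class of a fiber. It therefore permutes the curves contracted by $f_2$, hence the fibers, and the action descends to $D_2$.
\end{proof}

\section{Arithmetic preliminaries}

\subsection{Configurations}

In this section and the next, $\ell$ is $2$ or $3$ and $\mu$ is a cyclic group of order $\ell$. For $\lambda\neq0,1$, let $C_\lambda$ be the smooth projective curve
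\begin{equation}\label{curve.e}
 y^\ell=\frac{x(x-\lambda)}{x-1}.
\end{equation}
It is a $\mu$-cover of $\bp^1$ of genus $\ell-1$, branched at $0,1,\infty,\lambda$. For $\ell=2$ it is the Legendre curve.

\begin{definition}\label{config.d}
Let $K$ be an imaginary quadratic field and let $m\geq 1$. A \emph{configuration of type $(\ell,K,m)$} over an algebraically closed field $k$ of characteristic different from $\ell$ consists of:
\begin{enumerate}
\item distinct elements $\lambda_1,\dots,\lambda_m$ of $k\setminus\{0,1\}$;
\item an elliptic curve $E$ with $K\subseteq\End(E)\otimes\bq$;
\item for each $i$, a $\mu$-cover $C^i\to\bp^1$ branched exactly at $0,1,\infty,\lambda_i$, and a nonconstant morphism $\alpha_i\colon C^i\to E$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{none.l}
Suppose that $p\neq\ell$ is inert in $K$. There is no configuration of type $(\ell,K,m)$ in characteristic $p$ if $\ell=2$ and $m>(p-1)/2$, or if $\ell=3$ and $p=2$.
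\end{lemma}

\begin{proof}
The endomorphism ring of an ordinary elliptic curve embeds in $\bz_p$, so $E$ is supersingular. If $\ell=2$, each $C^i$ is then a supersingular Legendre curve. Hence the $\lambda_i$ are roots of the Deuring polynomial, which has degree $(p-1)/2$~\cite[V.4.1]{Sil}.

If $\ell=3$, the four branching exponents of $C^1$ are $\pm1$ and sum to zero modulo $3$. So they are $1,1,-1,-1$ in some order, and $C^1\cong C_\lambda$ for some $\lambda$. Equation~\eqref{curve.e} can be written
\begin{equation}\label{quad.e}
 x^2-(\lambda+y^3)x+y^3=0 .
\end{equation}
In characteristic two this is a separable double cover of the $y$-line, unramified away from the three roots of $y^3+\lambda$. These roots are permuted transitively by $\mu$, so all three are branch points. By the Deuring--Shafarevich formula, $C_\lambda$ has $2$-rank two. Thus it is ordinary, and has no nonconstant map to $E$.
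\end{proof}

\subsection{Reduction of configurations}

We need configurations which degenerate at all places above the primes we wish to exclude, and which survive at some place above each of the other primes.

\begin{proposition}\label{config.p}
Let $\ell=2$ and let $S_\ell$ be a finite set of odd primes, or let $\ell=3$ and $S_\ell=\{2\}$. Then there exist $K$ and $m$, with $m\ge2$ if $\ell=2$, with the following properties.
\begin{enumerate}
\item There is no configuration of type $(\ell,K,m)$ in any characteristic $p\in S_\ell$.
\item There is a configuration of type $(\ell,K,m)$ over $\ov\bq$ such that, for each prime $p\notin S_\ell\cup\{\ell\}$, the points $0,1,\infty,\lambda_1,\dots,\lambda_m$ have distinct reductions at some place of $\ov\bq$ above $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\ell=3$, take $K=\bq(\sqrt{-3})$, $m=1$, and $\lambda_1=2$. Completing the square in~\eqref{quad.e} gives the equation $w^2=y^6+4$ for $C_2$, and this curve maps to the elliptic curve $w^2=t^3+4$. Since $2$ is inert in $K$, statement (1) follows from Lemma~\ref{none.l}, and statement (2) is clear.

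For $\ell=2$, choose $m\ge2$ greater than $(p-1)/2$ for all $p\in S_2$. By Dirichlet's theorem we can choose $K$ so that the primes of $S_2$ are inert, all other primes up to $2^{4m+2}$ are split, and the discriminant satisfies $|d_K|>2^{m+2}$. Statement (1) again follows from Lemma~\ref{none.l}.

Write $2\cO_K=\mathfrak r\ov{\mathfrak r}$. For $n\geq0$, let $E_n$ be the elliptic curve over $\ov\bq$ with lattice $\mathfrak r^{-n}$. For $a<b$, the natural isogeny $E_a\to E_b$ is cyclic of degree $2^{b-a}$. Put $E:=E_0$, and let $\lambda_i$ be a Legendre parameter of $E_i$, for $1\le i\le m$. These curves have good reduction everywhere, so $\lambda_i$ and $1-\lambda_i$ are units away from $2$. By the theory of complex multiplication~\cite[Ch.~10]{Lang}, some element of $\Gal(\ov\bq/K)$ sends $j(E_n)$ to $j(E_{n+1})$ for all $n$. It is therefore enough to fix a place above an odd prime $p\notin S_2$ and to find $n$ such that the reductions $\ov E_{n+1},\dots,\ov E_{n+m}$ are pairwise nonisomorphic. This will also show that the $\lambda_i$ are distinct.

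Suppose that there is no such $n$. Using the natural isogenies, identify all the algebras $\End(\ov E_a)\otimes\bq$ with a single algebra $R\supseteq K$. For each $n$ there are integers $n<a_n<b_n\le n+m$ with $\ov E_{a_n}\cong\ov E_{b_n}$. We obtain an endomorphism $u_n$ of $\ov E_{a_n}$ whose kernel is nontrivial and cyclic, of order less than $2^m$. In particular $u_n\notin\bz$. Elements of $\cO_K\setminus\bz$ have norm at least $|d_K|/4>2^m$, so $u_n\notin K$. Thus $R$ is a quaternion algebra, ramified at $p$. Since it contains $K$, the prime $p$ is not split, and hence $p>2^{4m+2}$.

We now use the familiar fact that endomorphisms of small degree commute (cf.~\cite{GL}). As $|a_{n+1}-a_n|\le m$, both $u_n$ and $2^mu_{n+1}$ are endomorphisms of $\ov E_{a_n}$. Their commutator acts as zero on the tangent line, so its degree is divisible by $p$. But this degree is at most $4\cdot2^m\cdot2^{3m}<p$, so the commutator vanishes. Consequently all the $u_n$ lie in one imaginary quadratic field. They are integers of bounded norm there, so some $u$ is equal to $u_n$ for infinitely many $n$.

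Decompose the rational $2$-adic Tate module into the two eigenlines of $K$. The Tate module of $\ov E_a$ is then $2^{-a}\bz_2\oplus\bz_2$. Since $u$ preserves these lattices for arbitrarily large $a$, it preserves the first eigenline. But $K$ and $u$ generate $R$, and $R\otimes\bq_2$ is the full matrix algebra. This is a contradiction.
\end{proof}

\section{Fundamental groups and reduction}

\subsection{The main theorem and the construction}\label{construction.ss}

\begin{theorem}\label{main.t}
For every finite set $S$ of primes there is a smooth complex projective surface $X$ with the following properties.
\begin{enumerate}
\item If $p\notin S$, then $\pi_1(X)^{(p')}$ is the prime-to-$p$ fundamental group of a smooth projective variety over $\ov\bF_p$.
\item If $p\in S$, then $\pi_1(X)^{(p')}$ is not the prime-to-$p$ fundamental group of any normal projective variety over an algebraically closed field of characteristic $p$. The obstruction lies in $\pi_1(X)^{(2)}$ if $p$ is odd, and in $\pi_1(X)^{(3)}$ if $p=2$.
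\end{enumerate}
In particular, $\Ex(X)=S$.
\end{theorem}

The proof is completed in \S\ref{recover.ss}. Fix $\ell$, $S_\ell$, and a configuration over $\ov\bq\subset\bc$ as in Proposition~\ref{config.p}. We shall attach to them a surface $X_\ell$.

\medskip
{\bf Two curves.} Let $C\to\bp^1$ be the cover obtained by extracting $\ell$-th roots of $x$, of $x-1$, and of all the $x-\lambda_i$. Its group is $G_0=\mu^{m+2}$, and the inertia groups at its $m+3$ branch points are distinct subgroups of order $\ell$. The genus of $C$ is at least two. Each $C^i$ is the quotient of $C$ by the kernel of a character $\chi_i\colon G_0\to\mu$, and we also write $\alpha_i$ for the composition $C\to C^i\to E$.

Choose a point $P$ of order $\ell$ on $E$ and a point $P'$ with $\ell P'=P$. Let $\beta\colon D\to E$ be the $\mu$-cover obtained by extracting an $\ell$-th root of a function $r$ with divisor $(P)-(0)-\ell\bigl((P')-(0)\bigr)$. It is branched at $P$ and $0$, and $D$ has genus $\ell$.

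For $n\ge3$, consider the flat morphism
\[
 s_n\colon D^n\to E,\qquad (d_k)\mapsto\textstyle\sum_k\beta(d_k).
\]
It is smooth except at the finitely many points all of whose coordinates are ramification points of $\beta$. Its fibers are irreducible. Indeed, the fiber over $a$ is finite and flat over $\{x\in E^n:\sum x_k=a\}$, and generically it is obtained by extracting $\ell$-th roots of the $r(x_k)$. These functions are independent modulo $\ell$-th powers, as one sees from their orders along the divisors $x_k=P$.

\medskip
{\bf A fiber product.} Choose $\phi\in\End(E)\setminus\bz$. Let $B:=C\times E\times E$, with coordinates $(c,e_1,e_2)$ and with $G_0$ acting on the first factor. Let $\cH$ be the smallest $G_0$-stable set of morphisms $B\to E$ containing
\begin{equation}\label{maps.e}
 e_1,\qquad e_2,\qquad e_1+e_2,\qquad e_1+\phi(e_2),\qquad e_1+\alpha_i(c)\quad(1\le i\le m).
\end{equation}
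Define
\[
 Y:=\bigl\{\,(b,(d_{h,k}))\in B\times (D^4)^{\cH}\ :\ s_4(d_{h,1},\dots,d_{h,4})=h(b)\text{ for all }h\in\cH\,\bigr\}.
\]
The group $N:=(\mu^4)^{\cH}$ acts on $Y$ through the factors $D$. An element $g$ of $G_0$ acts by $(b,(d_{h,k}))\mapsto(gb,(d_{h\circ g,k}))$. Together they give an action of the $\ell$-group $G:=N\rtimes G_0$.

The morphism $Y\to B$ is flat with irreducible fibers. Hence $Y$ and the fibers of $Y\to C$ are irreducible. Using $s_3$, we see in the same way that the fibers of each $d_{h,k}\colon Y\to D$ are irreducible. Let $Y^\circ\subseteq Y$ be the open set where no quadruple $(d_{h,k})_k$ is a critical point of $s_4$. It is $G$-stable and smooth over $B$, and its complement has codimension at least three in every fiber.

The quotient $B':=Y/N$ is defined by the equations $\sum_kx_{h,k}=h(b)$, where $x_{h,k}:=\beta(d_{h,k})$. Forgetting the $x_{h,4}$ gives a $G_0$-equivariant isomorphism
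\begin{equation}\label{bprime.e}
 B'\cong C\times A,\qquad A:=E^2\times(E^3)^{\cH},
\end{equation}
where $G_0$ acts on $A$ by permuting factors.

\medskip
{\bf The surface.} Let $\bp$ be the projective space of the regular representation of $G$, and let $\bp^\circ$ be the open set on which $G$ acts freely. Its complement has codimension at least $|G|/2\geq3$, so $\bp^\circ$ is simply connected. Put
\[
 Q:=(Y\times\bp)/G\ \supseteq\ Q^\circ:=(Y^\circ\times\bp^\circ)/G,\qquad \pi:=\pi_1(Q^\circ(\bc)).
\]
Then $Q$ is projective, $Q^\circ$ is smooth, and $Q\setminus Q^\circ$ has codimension at least three. In any projective embedding, a general two-dimensional linear section of $Q$ is therefore a smooth projective surface contained in $Q^\circ$. Its fundamental group is $\pi$, by the Lefschetz theorem for smooth quasi-projective varieties~\cite[II.1.2]{GM}. We let $X_\ell$ be such a section, and $X'\subseteq Y^\circ\times\bp^\circ$ its \'etale $G$-cover.

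\subsection{The primes at which the group occurs}

\begin{proposition}\label{occurs.p}
If $p\notin S_\ell$, then $\pi^{(p')}$ is the prime-to-$p$ fundamental group of a smooth projective variety over $\ov\bF_p$.
\end{proposition}

\begin{proof}
Suppose first that $p\ne\ell$. Choose a place above $p$ as in Proposition~\ref{config.p}, and let $O$ be the strict henselization of its valuation ring in a sufficiently large number field. The curve $E$ extends to an elliptic curve over $O$. The covers $C\to\bp^1$ and $D\to E$ have degree prime to $p$, and their branch points extend to disjoint sections. So they extend, with their group actions, to tame covers by smooth projective curves over $O$. The morphisms $h\in\cH$ extend by the N\'eron property.

Thus the construction of $Q^\circ\subseteq Q$ can be carried out over $O$, and it commutes with passage to the special fiber because $|G|$ is invertible. The model of $Q^\circ$ is smooth over $O$, and its complement has codimension at least three in both fibers. By Bertini's theorem, the special fiber has a transversal two-dimensional linear section missing this complement. Any lifting of the linear space cuts out a smooth projective surface over $O$. The liftings are Zariski dense in the Grassmannian, so we may assume that the generic fiber of this surface has topological fundamental group $\pi$. By the specialization theorem~\cite[X.3.9]{SGA1}, its special fiber has prime-to-$p$ fundamental group $\pi^{(p')}$.

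Now suppose that $p=\ell$. Since $\bp^\circ$ is simply connected, $\pi$ is the fundamental group of the orbifold $[Y^\circ/G]$. The stabilizers are $\ell$-groups, so every Galois cover of degree prime to $\ell$ descends to the quotient space. The same is true for the orbifold $[(Y^\circ/N)/G_0]$, which has the same quotient space. Moreover, the complement of $Y^\circ/N$ in $B'$ has codimension at least three. Hence $\pi^{(p')}$ is the prime-to-$p$ completion of the fundamental group of $[B'/G_0]$.

By~\eqref{bprime.e}, this last group is $\pi_1(A)\rtimes\Delta$, where $\Delta$ is the fundamental group of $[C/G_0]$. Since $\Delta$ is generated by elements of order $\ell$, the prime-to-$p$ completion is that of the coinvariants $\pi_1(A)_{G_0}$. As $G_0$ permutes the factors of $A$, the coinvariants form a free abelian group of even rank. Thus $\pi^{(p')}$ is realized by a power of an elliptic curve.
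\end{proof}

\subsection{Recovering the configuration}\label{recover.ss}

We allow an extra factor in the following statement so that the cases $\ell=2$ and $\ell=3$ can be combined.

\begin{proposition}\label{recover.p}
Let $T$ be a smooth complex projective variety. Let $Z$ be a normal projective variety over an algebraically closed field $k$ of characteristic different from $\ell$, and suppose that
\[
 \pi_1(Z)^{(\ell)}\cong\pi_1(X_\ell\times T)^{(\ell)}.
\]
Then there is a configuration of type $(\ell,K,m)$ over $k$. If $\lambda'_1,\dots,\lambda'_m$ are its parameters, a finite \'etale cover of $Z$ maps onto a connected $\mu^{m+2}$-cover $C'$ of $\bp^1$ branched at $0,1,\infty,\lambda_1',\dots,\lambda'_m$.
\end{proposition}

\begin{proof}
Let $Z_1:=X'\times T$ and let $Z_2\to Z$ be the corresponding $G$-cover. Lemma~\ref{group.l} gives an equivariant isomorphism $\theta\colon H^1(Z_1)\to H^1(Z_2)$ which respects cup products.

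The projections of $Z_1$ to $C$ and to the copies of $D$ are pencils. To see this, recall that the fibers of the projections of $Y\times\bp$ to these curves are irreducible projective varieties of dimension $\dim Q-1$, finite over their images in $Q$. Their intersections with $X'$ are linear sections of codimension $\dim Q-2$, and so are nonempty and connected, by the Bertini connectedness theorem. We also have $H^1(Z_1)=H^1(Y^\circ)\oplus H^1(T)$, with $G$ acting trivially on the second summand. For a subgroup $N'$ of $G$, we write $e_{N'}\in\bq[G]$ for the projector onto the $N'$-invariants.

\medskip
{\bf The curve $C'$.} By~\eqref{bprime.e},
\[
 H^1(Y^\circ)^N=H^1(B')=H^1(C)\oplus H^1(A).
\]
The only characters of $G_0$ which occur in $H^1(A)$ are powers of the $\chi_i$. Consider the quotient of $C$ of genus one given by $y^2=x(x-\lambda_1)(x-\lambda_2)$ if $\ell=2$, and by $y^3=x(x-1)$ if $\ell=3$. Its character is not a power of any $\chi_i$. If $G_1$ is the kernel of this character in $G$, it follows that $(e_{G_1}-e_G)H^1(Z_1)$ is a nonzero subspace of $H^1(C)$. Proposition~\ref{transfer.p} now gives an equivariant pencil $Z_2\to C'$ with $H^1(C')=\theta H^1(C)$.

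The automorphism group of a curve of genus at least two acts faithfully on its $H^1$. So $G$ acts on $C'$ through a faithful action of $G_0$, and $C'/G_0\cong\bp^1$ because $H^1(C)^{G_0}=0$. The action is tame. Hence its nontrivial stabilizers are cyclic of order $\ell$, and by the Lefschetz formula each nontrivial element of $G_0$ has as many fixed points on $C'$ as on $C$. It follows that $C'\to\bp^1$ has exactly $m+3$ branch points, with the same inertia groups as $C\to\bp^1$. We match the branch points by their inertia groups and choose the coordinate so that they are $0,1,\infty,\lambda'_1,\dots,\lambda'_m$. Then $C'^i:=C'/\Ker\chi_i$ is a $\mu$-cover branched exactly at $0,1,\infty,\lambda'_i$, and $H^1(C'^i)=\theta H^1(C^i)$.

\medskip
{\bf Subspaces attached to $\cH$.} Fix $h\in\cH$ and $1\le j\le4$, and let $N'\subset N$ be the kernel of the projection to the factor indexed by $(h,j)$. Then $Y^\circ/N'$ is an open subset of $B'\times_ED$ whose complement has codimension at least three. Here $B'$ maps to $E$ by $x_{h,j}$, which is the projection for a product decomposition $B'\cong B''\times E$. Thus $B'\times_ED\cong B''\times D$, and
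\[
 (e_{N'}-e_N)H^1(Z_1)=d_{h,j}^*\Ker\bigl(\beta_*\colon H^1(D)\to H^1(E)\bigr)\neq0 .
\]
By Proposition~\ref{transfer.p}, $\theta(d_{h,j}^*H^1(D))$ is algebraic. Taking $N$-invariants, we find that $\theta(x_{h,j}^*H^1(E))$ is algebraic.

Put $U_h:=\sum_jx_{h,j}^*H^1(E)$ and $V_h:=h^*H^1(E)\subseteq H^1(B)$. Since $\sum_jx_{h,j}=h$, we have
\[
 H^1(B')=H^1(B)\oplus\bigoplus_{h}\bigoplus_{j\le3}x_{h,j}^*H^1(E),
 \qquad
 U_h=V_h\oplus\bigoplus_{j\le3}x_{h,j}^*H^1(E).
\]
Any two of the first three maps in~\eqref{maps.e} give subspaces spanning $H^1(E\times E)$. So $H^1(C)$ and the $V_{h'}$ with $h'\ne h$ span $H^1(B)$, and therefore
\[
 V_h=U_h\cap\Bigl(H^1(C)+\sum_{h'\neq h}U_{h'}\Bigr).
\]
This formula shows that $\theta V_h$ is algebraic for every $h\in\cH$.

\medskip
{\bf The elliptic curve.} Let $E'$ be the elliptic curve corresponding to $\theta V_{e_1}$. The subspaces $V_{e_1+e_2}$ and $V_{e_1+\phi(e_2)}$ are the graphs of two isomorphisms $u,u'\colon V_{e_1}\to V_{e_2}$, and $u^{-1}u'$ is $\phi^*$. Since the images of these graphs under $\theta$ are algebraic, $\End(E')\otimes\bq$ contains an element with the same characteristic polynomial as $\phi$. Hence it contains $K$.

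Similarly, $V_{e_1+\alpha_i}$ is the graph of the injection $\alpha_i^*\colon V_{e_1}\to H^1(C^i)$. We obtain a nonzero homomorphism $E'\to\Pic^0(C'^i)$, and by duality a nonconstant morphism $C'^i\to E'$. This completes the configuration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.t}]
Construct $X_2$ from $S_2:=S\setminus\{2\}$. If $2\notin S$, let $X:=X_2$. If $2\in S$, let $X$ be a smooth two-dimensional linear section of $X_2\times X_3$, so that $\pi_1(X)=\pi_1(X_2)\times\pi_1(X_3)$.

Statement (1) follows from Proposition~\ref{occurs.p} and the K\"unneth formula for fundamental groups. For (2), let $p\in S$, and take $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$. By Proposition~\ref{recover.p}, a normal projective variety in characteristic $p$ with pro-$\ell$ fundamental group $\pi_1(X)^{(\ell)}$ would yield a configuration of type $(\ell,K,m)$ in characteristic $p\in S_\ell$. This contradicts (1) of Proposition~\ref{config.p}.
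\end{proof}

\subsection{Monodromy}

\begin{corollary}\label{mon.c}
Let $X$ be the surface just constructed and let $p\in S$. Let $Z$ be a smooth projective geometrically connected variety over a henselian discretely valued field $F$ of residue characteristic $p$, with $\pi_1(Z_{\ov F})^{(p')}\cong\pi_1(X)^{(p')}$. Then, after a finite extension of $F$, there is a finite \'etale cover $Z'\to Z$ such that the inertia group acts on $H^1(Z'_{\ov F})$ with infinite image.
\end{corollary}

\begin{proof}
Choose $\ell$ as in the preceding proof and apply Proposition~\ref{recover.p} to $Z_{\ov F}$. After extending $F$, we may assume that all the resulting objects are defined over $F$. Suppose that the points $0,1,\infty,\lambda'_1,\dots,\lambda'_m$ have distinct reductions. Then the covers $C'^i\to\bp^1$ have good reduction, and so does $E'$, being an isogeny factor of their Jacobians. The configuration then specializes to characteristic $p$, which is impossible.

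Thus two of the points collide, and some four of them, suitably ordered, have a cross-ratio $\lambda$ which reduces to $1$. The curve $C'$ is the maximal abelian cover of exponent $\ell$ with its branch locus, so it maps onto $C_\lambda$. In the coordinates $x$ and $t:=(x-1)/(\lambda-1)$, equation~\eqref{curve.e} reduces to $y^\ell=x$ and to $y^\ell=(t-1)/t$. Hence $C_\lambda$ has a semistable reduction made of two rational curves meeting in $\ell$ points. The dual graph is not a tree, so by the Picard--Lefschetz formula (cf.~\cite[\S7]{AO}) inertia acts on $H^1(C_\lambda)$ with infinite image. This space embeds in the $H^1$ of an \'etale cover of $Z$.
\end{proof}

\begin{remark}
We do not know whether there are pro-$\ell$ examples for $\ell\ge5$, or examples in which the obstruction persists for all open subgroups.
\end{remark}

\section{Log varieties over a nodal curve}

We now compare log varieties with degenerations. In this section $\ell$ is again any prime invertible in the ground field.

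\subsection{Gluing along a fiber}\label{glue.ss}

For $i=1,2$, let $Y_i\to B_i$ be a morphism from a smooth projective variety onto a smooth curve. Suppose given an identification of a smooth fiber $Y_0$ of the first with a smooth fiber of the second, and ample line bundles on the $Y_i$ which agree on $Y_0$. Then $Y:=Y_1\cup_{Y_0}Y_2$ is a projective normal crossing scheme. It maps to the nodal curve $B_1\cup B_2$, and this map is smooth over a neighborhood of the node. Pulling back the usual log structure of the nodal curve makes $Y$ strictly semistable over the standard log point.

Over $\bc$, the \emph{nearby fiber} $Y_\eta$ is a fiber of the Betti realization $Y_{\log}\to\mathbf S^1$. Since the formation of $Y_{\log}$ commutes with strict base change, $Y_\eta$ is the pullback of $Y$ along the map from the connected sum $B_1\#B_2$ to $B_1\cup B_2$ which collapses the neck. If $Y$ is the log special fiber of a degeneration, then $Y_\eta$ is homeomorphic to the general fiber~\cite[\S4.1]{AO}.

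\subsection{The graph of an automorphism}

\begin{theorem}\label{kahler.t}
There is a projective strictly semistable log variety $Y$ over the standard log point over $\bc$ with the following properties.
\begin{enumerate}
\item There is no continuous map $g\colon Z\to Y_\eta$ from a compact K\"ahler manifold for which $g^*$ is injective on rational cohomology.
\item The group $\pi_1(Y_\eta)$ is not the fundamental group of a compact K\"ahler manifold.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B=\Gamma\backslash\mathbf H$ be the compact Shimura curve of discriminant $6$ with a full level structure of large level, and let $A\to B$ be the universal abelian surface. The real homology of the fibers is $\cV\oplus\cV$, where $\cV$ is the local system defined by $\Gamma\subset SL_2(\br)$. An elliptic element of order three in the unit group of the maximal order induces an automorphism $\sigma$ of $B$ with a fixed point $x$. If $\gamma$ is the genus of $B$, the Hurwitz formula shows that $\sigma$ has at most $\gamma+2$ fixed points. We may assume that $\gamma>4$. Then the diagonal $\Delta$ and the graph $\Delta_\sigma$ of $\sigma$ satisfy
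\begin{equation}\label{neg.e}
 \Delta\cdot(\Delta+\Delta_\sigma)\le(2-2\gamma)+(\gamma+2)<0 .
\end{equation}

Glue $Y_1:=A\times_BA$ to $Y_2:=A\times_B\sigma^*A$ along their common fiber $A_x\times A_x$. An ample bundle on $A$ induces ample bundles on the $Y_i$ which agree there. Let $\Sigma:=B\#B$, and let $\varphi=(\varphi_1,\varphi_2)\colon\Sigma\to B\times B$ collapse the neck and map the two halves onto $\Delta$ and $\Delta_\sigma$. Each $\varphi_i$ has degree two, and $Y_\eta$ is the pullback of $A\times A$ along $\varphi$. It is aspherical, and its fundamental group is an extension of $\pi_1(\Sigma)$ by $\Lambda_1\oplus\Lambda_2$, where $\Lambda_i\cong\bz^4$ comes from the $i$-th factor.

We use the theorem of Siu and Beauville in the following form~\cite[Ch.~2]{ABCKT}, \cite{Cat03}. If $Z$ is compact K\"ahler, every surjection from $\pi_1(Z)$ to a surface group of genus at least two factors through $f_*$, for a holomorphic map $f\colon Z\to\Sigma'$ with connected fibers onto a compact Riemann surface. If the kernel of the surjection is finitely generated, it is the image of the fundamental group of a general fiber $F$, and $\pi_1(\Sigma')$ is the given surface group.

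Suppose that (1) or (2) fails. We claim that there are then a map $g\colon Z\to Y_\eta$, a fibration $f$ as above, and a continuous map $h\colon\Sigma'\to\Sigma$ of degree $k\neq0$, such that $Z\to\Sigma$ is homotopic to $h\circ f$ and $\pi_1(F)$ has nonzero image in each $\Lambda_i$. If (2) fails, take for $g$ the classifying map and apply the second part of the theorem just quoted. If (1) fails, let $\omega$ be the orientation class of $\Sigma$. Since $g^*\omega\ne0$, the image of $\pi_1(Z)$ in $\pi_1(\Sigma)$ is not free, and so has finite index. This gives $f$ and $h$, with $g^*\omega=k[F]$. Let $\xi_i\in H^2(Y_\eta,\bq)$ be the pullback of an ample class under the $i$-th projection to $A$. If $\pi_1(F)\to\Lambda_i$ were zero, the resulting map from $F$ to the aspherical manifold $A$ would be null-homotopic. Then $g^*(\xi_i\omega)=0$, whereas $\xi_1^2\xi_2^2\omega\neq0$. This proves the claim. Replacing $Z$ by its complex conjugate if necessary, we may assume that $k>0$.

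The map $\varphi_ih$ has degree $2k$, so the monodromy of $\cV_i:=(\varphi_ih)^*\cV\otimes\bc$ has finite index in $\Gamma$. In particular it is irreducible and not unitary. By the claim, over the set $U\subseteq\Sigma'$ of regular values, $\cV_i$ is a constituent of the first homology of the fibers of $f$. By Deligne's theorem on the isotypic decomposition of a polarizable variation~\cite[1.13]{Del87}, $\cV_i|_U$ underlies a polarized complex variation of Hodge structure with at most two, adjacent, Hodge types. Both occur because the monodromy is not unitary. The Hodge line thus defines an equivariant holomorphic map from the universal cover of $U$ to the upper or the lower half plane. This gives a holomorphic or antiholomorphic map $U\to B$. As $B$ is compact and hyperbolic, it extends to a map $u_i\colon\Sigma'\to B$, which is homotopic to $\varphi_ih$. Its degree is positive, so it is holomorphic.

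The holomorphic map $(u_1,u_2)\colon\Sigma'\to B\times B$ represents the class $k(\Delta+\Delta_\sigma)$. Its image is an irreducible curve, which by~\eqref{neg.e} must be $\Delta$. Then $\Delta_\sigma$ is homologous to $\Delta$. This is impossible, since $\Delta\cdot\Delta_\sigma>0>\Delta\cdot\Delta$.
\end{proof}

\subsection{The graph of Frobenius}

A projective strictly semistable log variety $Y$ over $\ov\bF_q$ has a weight spectral sequence~\cite{Nak}, whether or not it is a special fiber. The logarithmic monodromy-weight conjecture, due to Kato (cf.~\cite[1.4]{KNU1}), predicts that on the cohomology $H^n(Y_\eta)$ of its nearby cycles, $N^r$ induces an isomorphism ${\rm Gr}^W_{n+r}\to{\rm Gr}^W_{n-r}$ for all $r\geq 0$.

Let $Y=Y_1\cup_{Y_0}Y_2$ be as in \S\ref{glue.ss}, of dimension $n$, and let $I\subseteq H^{n-1}(Y_0)$ be the sum of the images of the two groups $H^{n-1}(Y_i)$. The weight spectral sequence gives
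\[
 {\rm Gr}^W_{n+1}H^n(Y_\eta)=I^\perp,\qquad {\rm Gr}^W_{n-1}H^n(Y_\eta)=H^{n-1}(Y_0)/I,
\]
and $N$ is the evident map, up to sign. So in degree $n$ the conjecture says that cup product is nondegenerate on $I$.

\begin{theorem}\label{frob.t}
Let $f\colon W\to B$ be a projective strictly semistable family of relative dimension $d$ over a smooth projective geometrically connected curve over $\bF_q$. On the smooth locus of $f$, let $\cV\subseteq R^df_*\bq_\ell$ be a lisse subsheaf on which cup product is nondegenerate and whose geometric monodromy is absolutely irreducible. Let $x\in B(\bF_q)$ be a point with smooth fiber at which Frobenius has a single eigenvalue on $\cV$. If the logarithmic monodromy-weight conjecture holds in dimension $2d+1$, then Frobenius acts on $\cV_{\ov x}$ as a scalar.
\end{theorem}

\begin{proof}
We work over $\ov\bF_q$ and write $\Fr\colon B\to B$ for the $q$-Frobenius morphism. The schemes $W\times_BW$ and $W\times_B\Fr^*W$ are log smooth over $B$, endowed with the log structure of the critical values. They therefore have projective resolutions $Y_1$ and $Y_2$ which do not change the smooth fibers~\cite{Niz}. Both have fiber $Y_0=W_x\times W_x$ over $x$. A sufficiently large power of an ample bundle on $W$, corrected by exceptional divisors, gives ample bundles on the $Y_i$ which agree on $Y_0$. So we may glue as in \S\ref{glue.ss}.

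By the global invariant cycle theorem~\cite[6.2.12]{Del80}, the image of $H^{2d}(Y_i)$ in $H^{2d}(Y_0)$ is the space of invariants for the monodromy of $Y_i\to B$. Put $V:=\cV_{\ov x}$. Then $V\otimes V$ is an orthogonal direct summand of $H^{2d}(Y_0)$, stable under both monodromy groups. The conjecture thus implies that cup product is nondegenerate on $I\cap(V\otimes V)$.

Identify $V\otimes V$ with $\End(V)$, so that the pairing becomes $(u,v)\mapsto\pm\tr(uv^*)$. Let $u$ be Frobenius divided by its eigenvalue; it is a unipotent isometry of $V$. By Schur's lemma, the invariants for $Y_1$ are spanned by $1$. Those for $Y_2$ are spanned by the stalk of the isomorphism $\Fr^*\cV\cong\cV$, hence by $u$. Since
\[
 \tr(1)=\tr(u)=\tr(u^*)=\tr(uu^*)=\dim V,
\]
the element $u-1$ is orthogonal to both $1$ and $u$. Nondegeneracy forces $u=1$.
\end{proof}

\begin{corollary}
Let $q$ be odd, and let $X\subset\bp^{d+1}$ be a smooth hypersurface over $\bF_q$ whose Frobenius eigenvalues on $H^d$ are all roots of unity times $q^{d/2}$. If the logarithmic monodromy-weight conjecture holds in dimension $2d+1$, then Frobenius acts semisimply on $H^d(X_{\ov\bF_q})$.
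\end{corollary}

\begin{proof}
We may assume that $X$ has degree at least three, and we may enlarge $\bF_q$. We can then suppose that there is a single eigenvalue and that $X$ belongs to a Lefschetz pencil of hypersurfaces. It suffices to treat the vanishing cohomology $\cV$, whose complement has dimension at most one. The geometric monodromy of $\cV$ is absolutely irreducible, and it is either finite or open in the isometry group~\cite[4.4]{Del80}. If it is finite, a power of Frobenius centralizes it and so is a scalar. Otherwise it stays absolutely irreducible on every finite cover of the base. Pull the pencil back to a double cover branched at all the critical values, and blow up the nodes of the total space. The resulting family is strictly semistable, and Theorem~\ref{frob.t} applies.
\end{proof}

\end{document}
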